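# Ground State of a Homogeneous Bose Gas: The Range of Validity of the Universal Energy Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We determine when the Lee-Huang-Yang correction describes the ground-state energy of a dilute Bose gas with repulsive central forces. It is always an asymptotic upper bound, and it is attained if and only if the scattering length is built up at distances small compared with the healing length. In particular it holds for every fixed repulsive potential with finite scattering length. For ranges comparable to the healing length we prove, under a stability condition, the formula that replaces it.*

Condensates of ultracold atoms are usually described in terms of the density $\rho$ and the scattering length $a$ alone. Giorgini, Boronat and Casulleras [1] tested this assumption by diffusion Monte Carlo (DMC). At small $\rho a^3$ they found nearly the same correction to the mean-field energy for very different potentials, while broad soft spheres departed from the common curve as the density grew. They pointed out that the domain in which the universal law applies was not established. Here we find this domain for all repulsive central potentials, and we calculate the departure from it.

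With $\hbar^2/2m=1$, the law of Lee, Huang and Yang (LHY) [2,3] for the energy density is
$$
e=4\pi a\rho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o(\sqrt{\rho a^3})\Big].\tag{1}
$$
The leading term was proved by Dyson and by Lieb and Yngvason [4]. The second was obtained for suitably scaled soft potentials in [5], and as an upper bound for smooth potentials in [6]. Fournais and Solovej [7] proved the lower bound, with hard cores allowed. They require a range smaller than the healing length $\xi=(8\pi\rho a)^{-1/2}$ by a power of $\rho a^3$, or a tail that decays essentially like $r^{-s}$ with $s>4$. They suggested that finiteness of $a$ might suffice. The upper bound for all fixed repulsive potentials of compact support is recent [8], and Wu's logarithmic term is known as an upper bound for square-integrable ones [9]. These results give rates for the error, but they do not locate the boundary of (1). Finite-range corrections have been studied by effective field theory [10], and Bogoliubov's formula with a momentum-dependent coupling is known for weak interactions in a finite box [11].

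We take the Hamiltonian $\mathcal H_N=-\sum_i\Delta_i+\sum_{i<j}V(x_i-x_j)$ on a torus of side $L$. The potential $V:\mathbb R^3\to[0,\infty]$ is radial, measurable and periodized, with $0<a<\infty$, so it is integrable at infinity. Let $E(N,L)$ be the infimum of the quadratic form, and let $e$ be any limit point of $E(N,L)/L^3$ as $L\to\infty$, $N/L^3\to\rho$.

Let $f=1-\omega$ be the zero-energy scattering solution. Then $g=2\Delta f$ is a positive measure of mass $8\pi a$, equal to $Vf$ for bounded $V$. We call $\nu$ the distribution of $x/\xi$ under $g/8\pi a$. It records where the scattering length is accumulated. Writing $dk$ for $d^3k/(2\pi)^3$, define
$$
\mathcal B(\nu)=\frac12\int\Big[\sqrt{k^4+2k^2\hat\nu(k)}-k^2-\hat\nu(k)+\frac{\hat\nu(k)^2}{2k^2}\Big]dk,\tag{2}
$$
with $\mathcal B=-\infty$ if the radicand is negative somewhere. The point mass $\delta_0$ gives $\mathcal B(\delta_0)=2\sqrt2/15\pi^2$, and $\xi^{-5}\mathcal B(\delta_0)$ is the LHY term.

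**Theorem.** *There is a universal $c>0$ with the following property. Take any sequence of potentials and densities with $\rho a^3\to0$. Suppose that $\nu\to\nu_\infty$ vaguely, as is always true along a subsequence. Then:*

*(i) $\limsup\xi^5(e-4\pi a\rho^2)\le\mathcal B(\nu_\infty)$.*

*(ii) $\xi^5(e-4\pi a\rho^2)\to\mathcal B(\nu_\infty)$ if $\nu(|x|<c)\ge1/2$ along the sequence, or if $\nu_\infty$ is a probability measure with $\hat\nu_\infty\ge0$.*

*(iii) The universal law (1) holds if and only if $\nu_\infty=\delta_0$.*

Three families illustrate the statement.

1) Any fixed potential, for example a hard core with a tail $r^{-s}$, $s>3$. Here $\nu_\infty=\delta_0$ because $\xi\to\infty$.

2) Soft spheres $V=V_0\mathbf 1_{r<R}$ with $R=\lambda\xi$. Here $a/R\to0$ and $f\to1$ uniformly, so $\nu_\infty$ is uniform on the ball of radius $\lambda$.

3) A hard core with a weak repulsive shoulder whose range is a multiple of $\xi$. Here $\nu_\infty=p\,\delta_0+(1-p)\nu'$, where $\nu'$ describes the shoulder.

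In the proofs we set $\xi=1$ and $\varepsilon=1/\rho=8\pi a\to0$, so that the mean-field energy is $\rho/2$. The limit $L\to\infty$ is taken first. Periodic images of decaying kernels are then negligible, and momentum sums become integrals. Since $\nu$ is radial, $\hat\nu\to\hat\nu_\infty$ uniformly on compact subsets of $k\neq0$, and in limiting formulas we write $\hat\nu$ for $\hat\nu_\infty$. For a configuration $X$ we put
$$
n=\sum_j\delta_{x_j},\qquad \zeta=(n-\rho)/\sqrt\rho ,
$$
and $n(v)=\sum_jv(x_j)$.

We begin with the upper bound (i). As in [8], we combine a short-range Jastrow factor with long-range correlations. We evaluate the resulting state as a classical gas.

Choose $R$ with $\int_{|x|>R}V\le\varepsilon^3$. The pair density of the trial state will be $O(\rho^2)$, so this tail costs $o(1)$. At fixed $N$ and $L$, the energy is the increasing limit of the energies obtained by capping $V$ inside $R$, and our estimates do not depend on the cap. We may therefore take $V$ bounded and compactly supported. For large $R$ and a high cap, this moves $a$ by $O(\varepsilon^3)$ and leaves $\nu_\infty$ unchanged.

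Let $\kappa(x)=K^3\kappa_1(Kx)$, where $\kappa_1$ is a smooth radial probability density in the unit ball. A bar denotes convolution with $\kappa$. Put
$$
u=\omega-\bar\omega,\qquad \sigma_0=2\rho\hat u=\hat\nu(1-\hat\kappa)/k^2 .\tag{3}
$$
Newton's theorem gives $0\le u\le a\,\nu*(|x|^{-1}\mathbf 1_{|x|<1/K})$. Thus $\|u\|_p=O(\varepsilon)$ for $p<3$. Also $u\le1$ and $\bar\omega=O(\varepsilon)$. The pair factor is $F=f/\bar f$. The function $h=1-F^2$ has compact support, takes values in $[0,1]$, and obeys $|h-2u|\le C(u^2+\varepsilon u)$. Hence
$$
\rho\|h\|_1\le CK^{-2}+o(1),\qquad \|h-2u\|_2=o(\varepsilon).
$$

Fix $\delta>0$ and then take $K$ large. Choose real radial $\hat w_\pm\in C_c^\infty(\mathbb R^3\setminus\{0\})$ with $\hat w_-^2\le1-\delta/2$. Let $\Upsilon(t)=t^2/2$ for $|t|\le T=\varepsilon^{-1/10}$, extended so that $0\le\Upsilon''\le1$, $|\Upsilon'|\le2T$ and $|\Upsilon'''|\le1$. The grand-canonical trial state is
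$$
\Psi_N^2\propto\frac{z^N}{N!}\prod_{i<j}F^2(x_i-x_j)\,e^{-\mathcal U},\qquad
\mathcal U=\int[\Upsilon(w_+*\zeta)-\Upsilon(w_-*\zeta)]\,dx .\tag{4}
$$
We write $\sigma_1=\hat w_+^2-\hat w_-^2$ and $\sigma=\sigma_0+\sigma_1$, and we denote their real-space kernels by $\check\sigma_1$ and $\check\sigma$.

Let $D_xA=A(X\cup x)-A(X)$. The insertion rate $r(x)=z\prod_j[1-h(x-x_j)]e^{-D_x\mathcal U}$ satisfies
$$
\mathbb E\sum_iA(x_i,X\setminus x_i)=\mathbb E\int r(x)A(x,X)\,dx .\tag{5}
$$
Since $D_x\mathcal U=O(\varepsilon^{1/2}T)$, the density $\mathbb Er$ is at least $z(1-o(1))(1-\|h\|_1\mathbb Er)$. We can therefore tune $z$ so that $\mathbb Er=\rho$, with $r\le\rho(1+CK^{-2}+o(1))$.

Define $J$ by $D_yr(x)=-r(x)J(x,y)$, that is, $J=1-[1-h(x-y)]e^{-D_xD_y\mathcal U}$. Taylor's formula gives
$$
D_xD_y\mathcal U=\varepsilon\sum_\pm\pm\int\Upsilon''(w_\pm*\zeta)(s)\,w_\pm(s-x)w_\pm(s-y)\,ds+O(\varepsilon^{3/2})\sum_\pm(|w_\pm|*|w_\pm|)(x-y).\tag{6}
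$$
As an integral operator, therefore, $J\ge-\varepsilon(1-\delta/2+CK^{-2}+o(1))$. Also $\|J(x,\cdot)\|_2=O(\varepsilon)$.

Let $\mathcal L$ be the birth-and-death generator with form $\mathbb E\int r(D_xA)^2dx$. Two applications of (5) give the coercivity identity of [12],
$$
\mathbb E(\mathcal LA)^2=\mathbb E\!\int r(D_xA)^2+\mathbb E\!\iint r(x)r(y)\big[J\,D_xA\,D_yA+(1-J)(D_xD_yA)^2\big].
$$
It holds for bounded $A$ that vanish at large particle number, and these form a core because $r$ is bounded. Since $J\le1$, the right side is at least $(\delta/4)\,\mathbb E(A\mathcal LA)$. The kernel of $\mathcal L$ consists of the constants. Hence, uniformly in $\varepsilon$ and $L$,
$$
\operatorname{Var}A\le C\rho\,\mathbb E\int(D_xA)^2dx .\tag{7}
$$

By (7), the structure factor $S(k)$ is bounded and $\operatorname{Var}r=O(\rho)$. Applied to $(w_\pm*\zeta)^2$, it bounds the fourth moments of $w_\pm*\zeta$. The cutoff $T$ is thus rarely reached, and (6) gives $\mathbb E\|J(x,\cdot)-\varepsilon\check\sigma(x-\cdot)\|_2^2=o(\varepsilon^2)$.

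The centered variable $\tilde r=r-\rho+\sqrt\rho\,\check\sigma*\zeta$ satisfies $D_y\tilde r=-(r-\rho)J-\rho(J-\varepsilon\check\sigma)$. Using (7) once more,
$$
r-\rho=-\sqrt\rho\,\check\sigma*\zeta+\tilde r,\qquad\mathbb E\tilde r^2=o(\rho).\tag{8}
$$
Equation (5) gives $\operatorname{Cov}(n(v),n(v'))=\rho\int vv'+\operatorname{Cov}(\int vr,n(v'))$. Inserting (8) shows that $(1+\sigma)S-1\to0$ in $L^2(dk)$.

Again by (5), the pair density is $F^2(x)y(x)$ with $y=\mathbb E[r(0)r(x)e^{-D_0D_x\mathcal U}]$. From (6) and (8), uniformly in $x$,
$$
y(x)=\rho^2+\rho\int(\sigma^2S-\sigma_1)e^{ikx}dk+o(\rho).\tag{9}
$$

The Jackson-Feenberg identity $\int|\nabla\Psi|^2=-\frac12\int\Psi^2\Delta\log\Psi$ [13] expresses the energy density as
$$
\tfrac12\int q\,y\,dx+\tfrac14\mathbb E[r\,\Delta_xD_x\mathcal U],\qquad q=F^2(V-\Delta\log F).
$$
The mean of $D_x\mathcal U$ does not depend on $x$, so the second term is a covariance. In mean square, $\Delta_xD_x\mathcal U=\varepsilon^{1/2}\Delta\check\sigma_1*\zeta+o(\varepsilon^{1/2})$. By (8), that term tends to $\frac14\int k^2\sigma\sigma_1S\,dk$.

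The scattering equation gives
$$
\int q=\varepsilon+2\int f^2|\nabla\bar f^{-1}|^2=\varepsilon+2\int|\nabla\bar\omega|^2+O(\varepsilon^3),
$$
$$
q=\bar f^{-2}\big[\tfrac12\Delta f^2+f^2\Delta\log\bar f\big]=\tfrac12(g+\bar g+\Delta\omega^2)+O_{L^1}(\varepsilon^2).
$$
Here $\Delta f^2\ge0$, so $\|q\|_1=O(\varepsilon)$, and $|\widehat{\omega^2}(k)|\le C\varepsilon^2/|k|$. Thus $\rho\hat q\to\hat\nu(1+\hat\kappa)/2$ boundedly. The trial energy minus $\rho/2$ therefore tends to
$$
\int\Big[\frac{\hat\kappa^2\hat\nu^2}{4k^2}+\frac{\hat\nu(1+\hat\kappa)}4(\sigma^2S-\sigma_1)+\frac{k^2}4\sigma\sigma_1S\Big]dk
=\int\Big[\frac{k^2\sigma^2-2\hat\nu\sigma}{4(1+\sigma)}+\frac{\hat\nu^2}{4k^2}\Big]dk .\tag{10}
$$
The equality uses $S=1/(1+\sigma)$ and $\hat\kappa\hat\nu=\hat\nu-k^2\sigma_0$.

The last integrand is minimized at $1+\sigma=(1+2\hat\nu/k^2)^{1/2}$, where it equals the integrand of (2). Its infimum is $-\infty$ where the radicand is negative. On any annulus, $w_\pm$ can be chosen to approximate the minimizer subject to $1+\sigma\ge\delta$. Outside the annulus $\sigma=\sigma_0$, for which the integrand is integrable. Enlarging the annulus and then letting $\delta\to0$ gives $\mathcal B(\nu_\infty)$.

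Finally, (7) gives $\operatorname{Var}N=O(\rho L^3)$, and $E(N,L)$ is nondecreasing in $N$. Running the construction at a density slightly above $\rho$ transfers the bound to fixed $N$. This proves (i).

The lower bound in (ii) is harder, because it concerns the exact ground state. Lowering $V$ lowers the energy, so we may again take $V$ bounded and compactly supported.

The proof will fix a universal radius $c_0\le1$ and, for each $\theta>0$, a momentum $K_*(\theta)\ge2$. It uses only that, for some $\theta>0$ and $0<k_0\le K_*$,
$$
\nu(|x|<c_0)\ge\theta,\qquad \hat\nu\ge\tfrac14\ \text{ for }|k|\le k_0,\qquad \hat\nu\ge-o(1)\ \text{ for }|k|\le K_* .\tag{11}
$$
In the first case of (ii) take $\theta=1/3$ and $c=\min(c_0,1/K_*)$. Then (11) holds because $\sin t/t\ge5/6$ for $t\le1$ and $\sin t/t\ge-1/4$ always. In the second case $\nu$ converges weakly, and a nonzero measure of positive type charges every ball around the origin. So (11) holds there too.

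Let $N$ minimize $E(N,L)-N$, and call the minimum $L^3\Omega$. Since $E(N',L)\ge N'+L^3\Omega$ for all $N'$, it suffices to prove
$$
\liminf(\Omega+\rho/2)\ge\mathcal B(\nu_\infty).\tag{12}
$$
We may assume that $\Omega+\rho/2$ is bounded above. From now on $\Psi$ is the positive, translation-invariant ground state of these $N$ particles, and $\mathbb E$ refers to $\Psi^2$. Its $j$-particle densities are $\rho_j$, with $\rho_1=N/L^3$. Constants in $\lesssim$ depend only on $\theta$.

1) *Density bounds.* We use Theorem 1.1 of [14]. It states that a radial $V_0\ge0$, supported in $|x|\le c_0$ and with scattering length $a_0$, has thermodynamic energy density
$$
e_0(s)\ge4\pi a_0s^2\big[1-C\big(\sqrt{sa_0^3}+c_0^2a_0s\big)\big],
$$
with $C$ universal. Take $V_0=V\mathbf 1_{|x|<c_0}$. Its scattering solution is at least $f$, so $\theta a\le a_0\le a$.

Let $C_0$ be the localization error per particle of a smooth partition of unity into cubes of side of order one, and put $A_0=8(2+C_0)$. For a small universal $c_0$, the quoted bound gives $e_0(s_0)\ge A_0s_0$ at $s_0=A_0/2\pi a_0\lesssim\rho$. By convexity, $e_0(s)\ge A_0(s-s_0)$ for all $s$.

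Tiling space with separated copies of a cube shows that $j$ particles with Dirichlet conditions in it have energy at least $A_0j-C\rho$. We localize each particle with the partition and drop the repulsion between different cubes. For any union $Q$ of unit cubes this gives
$$
\mathcal H_m\ge A_0\,n(Q)-C_0m-C\rho|Q| .\tag{13}
$$
Taking for $Q$ the whole torus shows that the minimizing $N$ exists.

Multiply the Schrödinger equation by $\Psi$, integrate over $N-m$ particles, and drop their repulsion with the remaining $m$. As in [15], the Schwarz inequality shows that $G_m=\rho_m^{1/2}$ satisfies
$$
\mathcal H_mG_m\le[E(N,L)-E(N-m,L)]\,G_m\le mG_m .\tag{14}
$$
Consequently $\tilde G=G_m\prod_ie^{-|x_i|}$ has energy at most $2m\|\tilde G\|_2^2$.

Let $Q$ be the centered cube of half-side $\ell$, and choose $m=\lceil C\rho\rceil$ so that the last term of (13) is at most $A_0m/8$ in size. In the normalized state $\tilde G$ the mean of $n(Q)$ is then at most $m/4$. With probability at least $1/2$, at least half the particles lie outside $Q$.

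Let $n_0$ count the particles in a unit cube, and put $p=(\mathbb En_0^m)^{1/m}$. Translation invariance and the inequalities of Hölder and Minkowski give, with universal constants,
$$
C^{-m}\,\mathbb E(n_0-m)_+^m\le\|\tilde G\|_2^2\le2(Ce^{-\ell/2}p)^m .
$$
Thus $p\le m+Ce^{-\ell/2}p$. Fixing $\ell$ large gives $p\le2m\lesssim\rho$.

Equation (14) also implies $G_j\le e^je^{-\mathcal H_j}G_j\le e^je^{\Delta}G_j$, and so $\rho_j\le e^{2j}e^\Delta\rho_j$. The right side is controlled by the moments just bounded. Hence
$$
\rho_j\le(\Lambda\rho)^j\qquad(1\le j\le\rho),\qquad\Lambda=\Lambda(\theta).\tag{15}
$$

Now fix the positions of $l$ particles, and let $n$ count the others. For $v\ge0$ and $j+l\le\rho$, expansion in the densities (15) gives
$$
\rho_l\,\mathbb E[(v*n)^j\mid y_1,\dots,y_l]\le(\Lambda\rho)^l\big(\Lambda\rho\|v\|_1+j\|v\|_\infty\big)^j .
$$
Suppose that $\rho\|v\|_1\le b$ and $\|v\|_\infty\le\varepsilon^{1/2}b$. Taking $j=\lfloor\varepsilon^{-1/2}\rfloor$ shows that the fixed moments of $(v*n-2(\Lambda+1)b)_+$ are exponentially small. Below, every factor that multiplies $v*n$ is bounded by a superposition of such $l$-point weights, with total mass polynomial in $\rho$. We may therefore use the following rule.

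**(R)** In upper bounds, $v*n$ may be replaced by $Cb$ at an exponentially small cost.

2) *Fluctuation bounds.* Let $\psi(x,X')=\sqrt N\Psi(x,X')$. Write $\langle A\rangle=L^{-3}\int A\,dx\,dX'$ and $\|A\|^2=\langle|A|^2\rangle$. Inside these brackets, $n$ and $\zeta$ refer to $X'$.

We now choose a different $\kappa$. Its transform is a fixed smooth radial function of $k/K$ with values in $[0,1]$, equal to $1$ for $|k|\le K$ and to $0$ for $|k|\ge2K$. Here $K\ge K_*$ is large and is held fixed as $\varepsilon\to0$. Bars and the definitions (3) refer to this $\kappa$. Set
$$
\hat P(k)=\hat\kappa(8k),\qquad\chi=P*\psi,\qquad\psi_+=\psi-\chi,\qquad N_+=\|\psi_+\|^2 .
$$
Let $P_q$ and $N_q$ be the same objects with $K$ replaced by $q$.

Suppose $A=w*\zeta$, or $A=w'*\Theta(w*\zeta)$ with $\Theta$ Lipschitz and $\Theta(0)=0$, for kernels bounded in $L^1\cap L^2$. Since $\chi^2\lesssim|P|*\psi^2$,
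$$
\langle\chi^2A^2\rangle\lesssim\mathbb E\sum_i|P|(x_i)\,A(0;X\setminus x_i)^2\lesssim\rho\,\mathbb EA^2+O(1).\tag{16}
$$
Restoring particle $i$ in $A$ produces the $O(1)$ term, and (R) does the rest. The same bound holds with $P_q$ in place of $P$.

Next let $w$ be even, with $\|w\|_1\le b$ and $\hat w=0$ for $|k|\le q$. Then
$$
\mathbb E(w*\zeta)^2=\varepsilon\rho_1\|w\|_2^2+\langle\psi^2\phi\rangle,\qquad\phi=\varepsilon^{1/2}w*w*\zeta .
$$
The term $\langle(P_q*\psi)^2\phi\rangle$ vanishes because the Fourier supports are disjoint. By (16), the mixed term is $\lesssim N_q^{1/2}[b^2\mathbb E(w*\zeta)^2+o(1)]^{1/2}$. By (R), the remaining term is $\lesssim b^2N_q+o(1)$. Therefore
$$
\mathbb E(w*\zeta)^2\lesssim\|w\|_2^2+b^2N_q+o(1).\tag{17}
$$

Let $\Gamma$ be the kernel with $\hat\Gamma=(1-\hat P)/k^2$. Then
$$
|\Gamma(x)|\lesssim\Gamma_0(x):=|x|^{-1}(1+K|x|)^{-20},\qquad|u|\lesssim\varepsilon\,\nu*\Gamma_0 .
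$$
Apply (16) and (17) with $w=\rho u$. For $U=u*n$ and small $\varepsilon$, uniformly in the shift $y$,
$$
\langle\chi^2U(\cdot+y)^2\rangle\lesssim K^{-1}+K^{-4}N_+ .\tag{18}
$$

3) *Removal of the high momenta.* We complete a square in the potential, an idea from [7,14], but for one particle in the field of all the others. Put
$$
\mu=\tfrac12g*n,\qquad M_0=\tfrac12(g-\bar g),\qquad M=M_0*n=\mu-\bar\mu=-\Delta U .
$$
Summing $V(x-x_j)[\psi-f(x-x_j)\chi]^2\ge0$ over $j$ gives
$$
\tfrac12(V*n)\psi^2\ge\bar\mu(\psi^2-\psi_+^2)+2M\chi\psi-M\chi^2+\tfrac12[(g\omega)*n]\chi^2 .
$$
The momenta of $M$ exceed $K$ and those of $\chi$ are below $K/4$. Hence $\langle M\chi^2\rangle=0$. Also $Z=\Gamma*(M\chi)$ satisfies $-\Delta Z=M\chi$ and $P*Z=0$. Set
$$
\mathbf D=\nabla(\psi+Z),\qquad\mathcal D=\|\mathbf D\|^2\ge\|\nabla\chi\|^2 .
$$
Then $\langle|\nabla\psi|^2+2M\chi\psi\rangle=\mathcal D-\langle M\chi Z\rangle$, and $\langle M\chi Z\rangle=\langle\chi^2MU\rangle-\mathcal C$, where
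$$
\mathcal C=\tfrac12\Big\langle\int\Gamma(x-y)M(x)M(y)[\chi(x)-\chi(y)]^2dy\Big\rangle .
$$
Separating the diagonal in $MU$ we obtain
$$
E(N,L)/L^3\ge\mathcal D+\langle\bar\mu\psi^2\rangle+\langle\chi^2\,s*n\rangle-\langle\bar\mu\psi_+^2\rangle+\mathcal C-\mathcal T,\tag{19}
$$
with
$$
s=\tfrac12(g\bar\omega+\bar gu),\qquad\mathcal T=\sum_{j\ne l}\langle\chi^2M_0(x-x_j)u(x-x_l)\rangle .
$$

By (R), $|\langle\bar\mu\psi_+^2\rangle|\lesssim N_++o(1)$. Let $\eta(x)=K^3(1+K|x|)^{-4}$. Since $\nabla\chi=\kappa*\nabla\chi$,
$$
|\chi(x)-\chi(y)|\lesssim|x-y|(1+K|x-y|)^2(\eta*|\nabla\chi|^2)^{1/2}(x).
$$
Moreover $\eta(x-y)\eta(x-z)\lesssim\int\eta(x'-x)\eta(x'-y)\eta(x'-z)\,dx'$. It follows that
$$
|\mathcal C|\lesssim K^{-4}\langle(\eta*|M|)^2\,\eta*|\nabla\chi|^2\rangle,\qquad
|Z-\chi U|\lesssim K^{-3}(\eta*|M|)(\eta*|\nabla\chi|^2)^{1/2}.
$$
Rule (R) replaces $\eta*|M|$ by a constant. Together with (18), this gives
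$$
|\mathcal C|\lesssim K^{-4}\mathcal D+o(1),\qquad\|Z\|^2\lesssim K^{-1}+K^{-4}N_++K^{-6}\mathcal D .
$$
Since $N_q^{1/2}\le8\mathcal D^{1/2}/q+\|Z\|$, we find for large $K$
$$
N_q\lesssim\mathcal D/q^2+1/K\quad(q\le K),\qquad\text{in particular}\quad N_+\lesssim\mathcal D/K^2+1/K .\tag{20}
$$

It remains to estimate the three-body term. Let $\Xi(x,y,X'')$ be $\sqrt{N(N-1)}\,\Psi$ filtered by $P$ in $x$. Write $\Xi=\Xi_0+\Xi_+$, where $\Xi_0$ is also filtered by $P$ in $y$. Using $\chi^2=\kappa*\chi^2$,
$$
\mathcal T=L^{-3}\int dx\,dy\,dX''\,\Xi^2\int M_0(y')\,\kappa(y+y'-x)\,U(y+y';X'')\,dy' .
$$
The inner integral has only momenta above $K$ in $y$. We may therefore replace $\Xi^2$ by $2\Xi_0\Xi_++\Xi_+^2$.

Fix $y'$ and put $d\mathfrak m=L^{-3}|\kappa(y+y'-x)|\,dx\,dy\,dX''$. We apply the Schwarz inequality to the filter in $x$ and integrate over $x$, as in (16). Then (R) and (18) give
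$$
\int\Xi_+^2\,d\mathfrak m\lesssim\rho N_++o(1),\qquad\int\Xi_0^2U^2\,d\mathfrak m\lesssim\rho(K^{-1}+K^{-4}N_+).
$$

For $\int\Xi_+^2|U|\,d\mathfrak m$, split $\Gamma_0$ at the radius $\varepsilon^{0.3}$. By (R), the outer part of $|U|$ is $\lesssim K^{-2}$. By (15), the square of the inner part, integrated against $\Xi_+^2d\mathfrak m$, is $\lesssim\rho^2(\varepsilon^{1.3}+\varepsilon^{1.2})=o(\rho)$. Since $\|M_0\|_1\lesssim\varepsilon$, the Schwarz inequality yields
$$
|\mathcal T|\lesssim N_++1/K .
$$

Define the spectral measure $\Sigma_\varepsilon$ by $\mathbb E\,\zeta(v)^2=\int|\hat v|^2d\Sigma_\varepsilon$. Substituting $n=\rho+\sqrt\rho\,\zeta$ in $\langle\bar\mu\psi^2\rangle$, inequality (19) becomes
$$
\Omega+\frac\rho2\ge\mathcal D+\frac12\int\hat\kappa\hat\nu\,\big(d\Sigma_\varepsilon-\varepsilon\rho_1dk\big)+\langle\chi^2\,s*n\rangle-C\big(N_++K^{-4}\mathcal D+K^{-1}\big).\tag{21}
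$$

4) *Compactness.* Let $\hat w(k)=\hat\kappa(k/2)-\hat\kappa(2Kk/K_*)$. This equals $1$ for $K_*\le|k|\le2K$ and vanishes for $|k|\le K_*/2$. Also $\|w\|_1\lesssim1$. By (17) and (20),
$$
\int\hat w^2d\Sigma_\varepsilon\lesssim K^3+\mathcal D/K_*^2 .
$$
Choose $K_*(\theta)$ so that negative values of $\hat\nu$ above $K_*$ cost at most $\mathcal D/4$ plus a constant in (21). By (11), (17) and (20), those below $K_*$ cost $o(1)(1+\mathcal D)$. The term containing $s$ is $O(1)$ by (R), because $s$ may be replaced by $\kappa*s$ and $\|s\|_1\lesssim K\varepsilon^2$.

At fixed $K$, it follows that $\mathcal D$, $N_+$ and $\Sigma_\varepsilon(|k|\le k_0)$ are bounded. By (17), $\Sigma_\varepsilon$ is then bounded on every compact set. In particular, $\rho_1$ and $\langle\chi^2\rangle$ both equal $\rho+O(\sqrt\rho)$. By (16),
$$
\langle\chi^2\,s*n\rangle=\rho^2\!\int s+o(1)\longrightarrow\int\frac{\hat\kappa(2-\hat\kappa)\hat\nu^2}{4k^2}\,dk .\tag{22}
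$$

Along a subsequence, $\zeta$ converges in law on test functions with compactly supported Fourier transform. The limit is a stationary field, whose spectral measure we call $\Sigma$. By Fatou's lemma we may also assume that
$$
\Sigma_\varepsilon\to\Sigma+\Sigma',\qquad\Sigma'\ge0 .
$$
The measure $\Sigma'$ accounts for rare large fluctuations, which we have not excluded.

We need one replacement formula. Let $A$ be a bounded band-limited field, built from the fields $w'*\Theta(w''*\zeta)$ with $\Theta$ smooth and bounded. It may be multiplied by one band-limited linear field. Then
$$
\varepsilon\langle\chi^2A\rangle=\mathbb EA+o(1).\tag{23}
$$
To see this, write $\psi^2-\chi^2=2\chi\psi_++\psi_+^2$. By (16) and (R), this difference contributes $O(\varepsilon^{1/2})$. Next, $\varepsilon\langle\psi^2A\rangle=\varepsilon L^{-3}\mathbb E\sum_iA(x_i;X\setminus x_i)$, and restoring particle $i$ costs $O(\varepsilon^{1/2})$. In the resulting sum, $\varepsilon n=1+\varepsilon^{1/2}\zeta$ may be smoothed because $A$ is band-limited. This proves (23).

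5) *The remaining kinetic energy.* We use $\mathcal D\ge2\langle\mathbf D\cdot\mathbf G\rangle-\|\mathbf G\|^2$ with
$$
\mathbf G=\mathbf F\chi+P*(\mathbf F'\chi).
$$
The first part detects $\Sigma$ and the second detects $\Sigma'$.

Let $\Theta_T$ be a smooth bounded odd function with $\Theta_T(t)=t$ for $|t|\le T$, $0\le\Theta_T'\le1$ and bounded second derivative. Let $\hat v,\hat w_0\in C_c^\infty$ be real and even, with $\hat w_0=1$ on the support of $\hat v$. Take
$$
\mathbf F=\varepsilon^{1/2}\nabla v*\Theta_T(w_0*\zeta).
$$
Both $\mathbf F$ and $\operatorname{div}\mathbf F$ are $O(\varepsilon^{1/2})$. As $\varepsilon\to0$ and then $T\to\infty$, we claim
$$
2\langle\nabla\psi\cdot\mathbf F\chi\rangle\to\int k^2\hat v\,(d\Sigma-dk),\quad
2\langle\nabla Z\cdot\mathbf F\chi\rangle\to\int k^2\sigma_0\hat v\,d\Sigma,\quad
\|\mathbf F\chi\|^2\to\int k^2\hat v^2d\Sigma .\tag{24}
$$

For the first limit, integration by parts gives
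$$
2\langle\nabla\psi\cdot\mathbf F\chi\rangle=-\langle\psi^2\operatorname{div}\mathbf F\rangle+\langle\psi_+^2\operatorname{div}\mathbf F\rangle-2\langle\psi_+\mathbf F\cdot\nabla\chi\rangle .
$$
The last two terms are $O(\varepsilon^{1/2})$. Restore the missing particle in $\zeta$ and expand $\Theta_T$. The first term becomes
$$
-\mathbb E[(\Delta v*\zeta)\,\Theta_T(w_0*\zeta)]+\Big(\int w_0\,\Delta v\Big)\mathbb E\,\Theta_T'(w_0*\zeta)+o(1).
$$
These random variables are uniformly integrable, so they pass to the limiting field. Letting $T\to\infty$ gives the claim.

For the second limit, write $\langle\nabla Z\cdot\mathbf F\chi\rangle=-\langle M\chi\,\Gamma*\operatorname{div}(\mathbf F\chi)\rangle$. Since $\mathbf F\chi$ is band-limited, $\Gamma$ and $M$ may be smoothly cut off at a fixed large momentum. Then $\|M\chi\|=O(1)$ by (16). Moving $\chi$ through $\nabla\Gamma$ changes the other factor by $O(\varepsilon^{1/2})\|\nabla\chi\|$ in norm. What remains is $-\langle\chi^2M\,\Gamma*\operatorname{div}\mathbf F\rangle$, with $M=\frac12\varepsilon^{1/2}(\nu-\bar\nu)*\zeta$. Formula (23) gives its limit. The third limit follows directly from (23).

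For the second part of $\mathbf G$, take $w$ from step 4 and put
$$
\beta=w*\zeta,\qquad\beta'=\beta-\Theta_{T'}(\beta),\qquad\mathbf F'=-2\varepsilon^{1/2}\nabla\Delta^{-1}w*\beta',\qquad d=\int\hat w^2d\Sigma' .
$$
We send $T'\to\infty$ after $\varepsilon\to0$ and before $T\to\infty$. Then $\mathbb E\beta\beta'$ and $\mathbb E\beta'^2$ tend to $d$, while $\mathbb E|\beta'|\to0$.

Since $P*\mathbf D=\nabla\chi$,
$$
2\langle\mathbf D\cdot P*(\mathbf F'\chi)\rangle=2\varepsilon^{1/2}\langle\chi^2\,w*\beta'\rangle .
$$
With $\psi^2$ in place of $\chi^2$, the expansion used for the first limit in (24) shows that this tends to $2d$. By (16) and (R), the replacement costs at most $C[(N_+d)^{1/2}+N_+]$ in the limit.

By (16) again, the limit of $\|\mathbf F'\chi\|^2$ is $\lesssim d/K_*^2$. The cross term $\langle\mathbf F\chi\cdot P*(\mathbf F'\chi)\rangle$ is at most $C_{T,K}\mathbb E|\beta'|+o(1)$, by the proof of (16) with first powers, so it disappears. Increasing $K_*(\theta)$ if necessary, the second part of $\mathbf G$ contributes at least $d-CN_+$. Altogether,
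$$
\liminf(\mathcal D+CN_+)\ge\int k^2[(1+\sigma_0)\hat v-\hat v^2]\,d\Sigma-\int k^2\hat v\,dk+d .\tag{25}
$$
By uniform approximation, (25) holds for every continuous even $\hat v$ of compact support.

6) *Optimization.* By (20), the terms in (21) that contain $\mathcal D$ and $N_+$ are at least $\gamma(\mathcal D+CN_+)-C/K$, with $\gamma=1-C'/K^2$.

Let $0\le\varphi\le1$ be a continuous radial cutoff that vanishes near $k=0$ and equals $1$ for $|k|\ge k_0$. By (11), inserting $\varphi$ in $\int\hat\kappa\hat\nu\,d\Sigma_\varepsilon$ can only lower it. We can then pass to the limit in this integral. The part due to $\Sigma'$ contributes at least $-d/8$ to (21), which $\gamma d$ compensates.

Choose $\hat v=-\varphi t$, where $t(k)$ is the larger root of
$$
t^2+(1+\sigma_0)t=\hat\kappa\hat\nu/(2\gamma k^2).
$$
The root is real by (11) and $K_*\ge2$, and it vanishes for $|k|\ge2K$. The total coefficient of $d\Sigma$ is now $\gamma k^2\varphi(1-\varphi)t^2\ge0$. Dropping this term and letting $\varphi\to1$, we obtain from (21), (22) and (25)
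$$
\liminf\Big(\Omega+\frac\rho2\Big)\ge\int\Big[\gamma k^2t-\frac{\hat\kappa\hat\nu}2+\frac{\hat\kappa(2-\hat\kappa)\hat\nu^2}{4k^2}\Big]dk-\frac CK .
$$
For $|k|\le K$ the integrand differs from that of (2) by $O((1-\gamma)/k^2)$. For $K\le|k|\le2K$,
$$
\gamma k^2t=\frac{\hat\kappa\hat\nu}2-\frac{\hat\kappa(1-\hat\kappa)\hat\nu^2}{2k^2}-\frac{\hat\kappa^2\hat\nu^2}{4k^2}+O(K^{-4}),
$$
so the integrand there is $O(K^{-4})$. The part of (2) beyond $K$ is $O(1/K)$. The right side is therefore at least $\mathcal B(\nu_\infty)-C/K$. Letting $K\to\infty$ proves (12), and with (i) this proves (ii).

We turn to the consequences. The derivative of the bracket in (2) with respect to $\hat\nu$ is
$$
(1+2\hat\nu/k^2)^{-1/2}-1+\hat\nu/k^2 ,
$$
which is positive except at $\hat\nu=0$. If $\nu_\infty\neq\delta_0$, then $\hat\nu_\infty(k)<1$ for all $k\neq0$. Hence $\mathcal B(\nu_\infty)<\mathcal B(\delta_0)$, and (i) rules out (1). If $\nu_\infty=\delta_0$, then (ii) gives (1). This proves (iii).

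For the first family of potentials, (1) therefore holds with no condition on the decay. This settles, for radial potentials, the possibility raised in [7]. For soft spheres, (1) holds exactly when $R/\xi\to0$.

Outside the universal regime, put $\Phi(\nu)=\mathcal B(\nu)/\mathcal B(\delta_0)$. By (ii) and dominated convergence,
$$
e=4\pi a\rho^2\Big[1+\frac{128}{15\sqrt\pi}\,\Phi(\nu)\sqrt{\rho a^3}+o(\sqrt{\rho a^3})\Big],\tag{26}
$$
uniformly over all repulsive central potentials that accumulate half of their scattering length within $c\xi$. This covers soft spheres with $\lambda<c$. The second case of (ii) covers the third family, for any shape of the shoulder, whenever $p\ge1/5$.

The function $\Phi$ can be expanded when $\nu$ is supported in a small ball of radius $\lambda$. Subtract $\hat\nu^3/4k^4$ from the integrand of (2), and expand the rest to first order in $\hat\nu-1=-k^2\mathbb E_\nu|x|^2/6+O(k^4\lambda^4)$. The remainders integrate to $O(\lambda^3)$. The integrals needed are
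$$
\int_0^\infty\Big(1-\frac{\sin rt}{rt}\Big)\frac{dt}{t^2}=\frac{\pi r}4,\qquad
\int_0^\infty\Big(\frac{t^5}{\sqrt{t^2+2}}-t^4+t^2-\frac32\Big)dt=-\frac{32\sqrt2}{15}.
$$
With $x_1,x_2,x_3$ drawn independently from $\nu$, they give
$$
\Phi=1-\frac{15\pi}{64\sqrt2}\,\mathbb E_\nu|x_1+x_2+x_3|+\frac23\,\mathbb E_\nu|x|^2+O(\lambda^3).
$$
For the uniform ball the two averages are $56079\lambda/44800$ and $3\lambda^2/5$. For soft spheres, then,
$$
\Phi\simeq1-0.652\,\frac R\xi+0.4\Big(\frac R\xi\Big)^2 .\tag{27}
$$

Table I compares (27) with the energies published in [1]. The formula reproduces the sign and size of the departure from (1). This comparison is only an illustration, since we have not evaluated $c$ or bounded the error in (26) at finite density. For hard spheres at $\rho a^3=10^{-4}$ the data give the ratio $0.90(2)$, so higher orders are visible there.

**TABLE I.** Correction to the mean-field energy of soft spheres, divided by the LHY term.

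| $\rho a^3$ | $R/a$ | $R/\xi$ | Eq. (27) | DMC, from Ref. [1] |
|---|---|---|---|---|
| $10^{-5}$ | 5 | 0.08 | 0.95 | 0.91(5) |
| $10^{-5}$ | 10 | 0.16 | 0.91 | 0.86(5) |
| $10^{-4}$ | 5 | 0.25 | 0.86 | 0.87(2) |
| $10^{-4}$ | 10 | 0.50 | 0.77 | 0.77(2) |

To summarize, the LHY term is the largest second-order correction that a repulsive central potential can produce. It is attained precisely when the scattering length is accumulated well inside the healing length. Beyond that domain, and under the stability conditions of (ii), the correction is given by (2). The argument gives no rate for the error, and it does not treat attractive wells.

**References**

[1] S. Giorgini, J. Boronat and J. Casulleras, Phys. Rev. A **60**, 5129 (1999).

[2] N. N. Bogoliubov, J. Phys. (USSR) **11**, 23 (1947).

[3] T. D. Lee, K. Huang and C. N. Yang, Phys. Rev. **106**, 1135 (1957).

[4] F. J. Dyson, Phys. Rev. **106**, 20 (1957); E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998).

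[5] A. Giuliani and R. Seiringer, J. Stat. Phys. **135**, 915 (2009); B. Brietzke and J. P. Solovej, arXiv:1901.00537.

[6] H.-T. Yau and J. Yin, J. Stat. Phys. **136**, 453 (2009).

[7] S. Fournais and J. P. Solovej, Ann. of Math. **192**, 893 (2020); Invent. Math. **232**, 863 (2023), arXiv:2108.12022.

[8] G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, arXiv:2603.13084 and arXiv:2609.25314.

[9] T. T. Wu, Phys. Rev. **115**, 1390 (1959); M. Brooks, J. Oldenburg, D. Saint Aubin and B. Schlein, *Third order upper bound for the ground state energy of the dilute Bose gas* (2025).

[10] E. Braaten, H.-W. Hammer and S. Hermans, Phys. Rev. A **63**, 063609 (2001).

[11] R. Seiringer, Commun. Math. Phys. **306**, 565 (2011).

[12] A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, J. Funct. Anal. **232**, 222 (2006); Yu. Kondratiev, T. Kuna and N. Ohlerich, Electron. J. Probab. **18**, no. 42 (2013).

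[13] H. W. Jackson and E. Feenberg, Ann. Phys. (N.Y.) **15**, 266 (1961).

[14] B. Brietzke, S. Fournais and J. P. Solovej, Commun. Math. Phys. **376**, 323 (2020), arXiv:1901.00539.

[15] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).
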